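# An octic surface has at most 172 nodes, and a plane curve of degree 12 can have 40 cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lower Miyaoka's 1984 bound for the number of nodes on a complex octic surface in $\mathbb P^3$ from 174 to 172. We also show that the maximal number of cusps on a plane curve of degree 12 with simple singularities is exactly 40. No computer calculation is used.

## 1. Results

We work over $\mathbb C$.

### Nodes on octics

Let $\mu(d)$ be the maximal number of nodes on a surface of degree $d$ in $\mathbb P^3$ with no other singularities. It is known only for $d\le 6$: Beauville [Be] proved $\mu(5)=31$, and Barth [Ba] and Jaffe–Ruberman [JR] proved $\mu(6)=65$. For octics, Varchenko [Va] proved $\mu(8)\le180$, and the best previous bounds were
$$168\le\mu(8)\le174,$$
due to Endraß [En] and Miyaoka [Mi]. To my knowledge the upper bound has not been improved since 1984.

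**Theorem A.** *An octic surface in $\mathbb P^3$ with only ADE singularities has at most 172 singular points. In particular, $\mu(8)\le172$.*

This does not determine $\mu(8)$. The existence of octics with 169 to 172 nodes remains open.

### Cusps on plane curves

Let $k(d)$ be the maximal number of ordinary cusps on a reduced plane curve of degree $d$ with only ADE singularities. The previous bounds in degree 12 were
$$39\le k(12)\le40.$$
The lower bound is due to Hirano [Hi] and the upper bound to Hirzebruch and Ivinskis; see [Hz] and the survey [GS].

**Theorem B.** *Let $F(x,y,z)$ be the discriminant with respect to $T$ of*
$$z^3T^3+(y^3-x^3)T^2+3xy^2\,T+(3x^2y+z^3).$$
*The curve $F=0$ is irreducible of degree 12, and its singularities are exactly 40 ordinary cusps. Hence $k(12)=40$.*

*Its Alexander polynomial is $(t^2-t+1)^5$, and the elliptic curve $Y^2=X^3+F(x,y,1)$ has rank 10 over $\mathbb C(x,y)$.*

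The largest exponent I know of in the literature for an irreducible curve with only nodes and ordinary cusps is 4, due to Cogolludo-Agustín and Libgober [CL].

### Method

Let $S$ be a projective surface with ADE singularities and minimal resolution $\widetilde S$. A singular point $p$ has a Milnor number $n_p$ and a local group $G_p\subset SL_2(\mathbb C)$. Put
$$m_p=n_p+1-\frac1{|G_p|},\qquad e(S)=c_2(\widetilde S)-\sum_p m_p .$$
A node has $m_p=3/2$, an $A_2$ point has $m_p=8/3$, and always $m_p\ge 3/2$. If $K_S$ is nef, the orbifold Bogomolov–Miyaoka–Yau inequality [Mi] says
$$K_S^2\le 3e(S).\tag{1}$$
The bounds 174 and 40 both come from (1).

Roulleau [Ro] studies the ADE configurations on K3 surfaces for which (1) is an equality. A count, in his case the length of a discriminant group, shows that so many singularities force extra structure. That structure then either produces the surface or gives a contradiction. We consider surfaces of general type close to equality in (1).

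For octics, we use Riemann–Roch, which forces twisted symmetric differentials to exist. Symmetric differentials on nodal surfaces have previously been used to study hyperbolicity; see [BTV] and its references. The new step is to attach them to Simpson's Higgs bundle $\Omega\oplus\mathcal O$ [Si]. This gives a stable Higgs bundle of rank 5 whose Bogomolov inequality is stronger than (1). Enlarging a bundle until it violates Bogomolov's inequality is in the spirit of Mumford's and Reider's method.

For plane curves, Roulleau's lattice count forces triple covers, and this is consistent with our construction.

## 2. Proof of Theorem A

Let $S\subset\mathbb P^3$ be an octic with only ADE singularities. Let $\mathcal S$ be the associated orbifold, that is, the smooth Deligne–Mumford stack with local charts $[\mathbb C^2/G_p]$. Let $\Omega$ be its cotangent bundle and $H$ the hyperplane class. Then
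$$H^2=8,\qquad \det\Omega=\mathcal O(4),\qquad c_1(\Omega)^2=128,\qquad c_2(\Omega)=e:=304-\sum_p m_p.$$

The degree of a torsion-free sheaf $\mathcal F$ is $c_1(\mathcal F)\cdot H$, and its slope is its degree divided by its rank. Degrees can be computed on a general plane section, which avoids the singular points.

A *Higgs bundle* is a vector bundle $E$ with an $\mathcal O$-linear map $\theta:E\to E\otimes\Omega$ whose contractions $\theta_v$ with local vector fields commute. It is *semistable* if no nonzero $\theta$-invariant subsheaf has larger slope than $E$.

### 2.1. Results we use

**(I) Semistability of $\Omega$** (Enoki; see [Gu, Theorem A]). The tangent sheaf of a projective variety with canonical singularities and ample canonical class $K$ is slope semistable with respect to $K$. So $\Omega$ is semistable of slope 16.

**(II) Bogomolov's inequality for Higgs bundles** ([Si, Proposition 3.4]; for the semistable form see [La]). A Higgs bundle $E$ of rank $r$ on a smooth projective surface, semistable with respect to an ample class, satisfies
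$$\operatorname{ch}_2(E)\le \frac{c_1(E)^2}{2r}.\tag{2}$$

**(III) Smooth covers** [KV]. A smooth separated Deligne–Mumford quotient stack with projective coarse space has a finite flat surjective cover by a smooth projective scheme. This applies to $\mathcal S$, which is the quotient of its frame bundle by $GL_2$.

**(IV) Orbifold Riemann–Roch** [Ka]. For a vector bundle $V$ on $\mathcal S$,
$$\chi(V)=\int_{\mathcal S}\operatorname{ch}(V)\operatorname{td}(\mathcal S)+\sum_p\frac1{|G_p|}\sum_{1\ne g\in G_p}\frac{\operatorname{tr}(g\mid V_p)}{\det(1-g\mid\mathbb C^2)}.$$

The following consequence of (II) and (III) is standard. We include its proof.

**Lemma 1.** *Inequality (2) holds for every semistable Higgs bundle $(E,\theta)$ on $\mathcal S$.*

*Proof.* Take a cover $\pi:X\to\mathcal S$ as in (III), with $X$ connected. The class $\pi^*H$ is ample. Composing $\pi^*\theta$ with $\pi^*\Omega\to\Omega_X$ makes $\pi^*E$ a Higgs bundle. Chern numbers are multiplied by $\deg\pi$, so it suffices to show that $\pi^*E$ is semistable.

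Suppose it is not. Put $k=\mathbb C(S)$, let $k'$ be a Galois closure of $\mathbb C(X)/k$, and let $X'$ be the normalization of $X$ in $k'$. Consider the saturated subsheaves of $E_{X'}$ whose generic fibres are preserved by all $\theta_v$ with $v\in\operatorname{Der}_{\mathbb C}(k)$. Since $\pi^*\Omega\to\Omega_X$ is generically an isomorphism, one of them has larger slope than $E_{X'}$.

This class of subsheaves is closed under intersections and saturated sums. It therefore has a unique largest member $\mathcal F'$ of maximal slope. By uniqueness, $\mathcal F'$ is Galois invariant. Its generic fibre descends to $k$ and defines a saturated $\theta$-invariant subsheaf $\mathcal F\subset E$.

Outside finitely many points, $\mathcal F$ is a subbundle and pulls back to $\mathcal F'$. Degrees are multiplied by $[k':k]$, so $\mathcal F$ destabilizes $E$. This is a contradiction. ∎

### 2.2. Many singularities force symmetric differentials

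Put $W=(\operatorname{Sym}^2\Omega)(-2)$.

**Lemma 2.** $\displaystyle h^0(W)\ge\sum_p(2n_p+1)-514.$

*Proof.* The bundle of trace-free endomorphisms $\operatorname{End}_0\Omega\cong(\operatorname{Sym}^2\Omega)(-4)$ is self-dual, and $W=(\operatorname{End}_0\Omega)(2)$. Hence $W^\vee\otimes\mathcal O(4)\cong W$. Serre duality gives $h^2(W)=h^0(W)$, so
$$2h^0(W)\ge\chi(W).$$

We use (IV) to compare $\chi(W)$ with $3\chi(\mathcal O(2))=3(10+10)=60$. The bundle $\operatorname{End}_0\Omega$ has $c_1=0$ and $\operatorname{ch}_2=128-4e$. The integral terms therefore differ by $128-4e$.

If $g\in G_p$ has trace $\tau_g$ on $\mathbb C^2$, then $\det(1-g)=2-\tau_g$, and $g$ has trace $\tau_g^2-1$ on $W_p$. Also $\sum_{g\in G_p}\tau_g=0$, because $G_p$ fixes no nonzero vector. So the local terms at $p$ differ by
$$\frac1{|G_p|}\sum_{g\ne1}\frac{\tau_g^2-4}{2-\tau_g}=-\frac1{|G_p|}\sum_{g\ne1}(2+\tau_g)=-2+\frac4{|G_p|}.$$
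Adding these contributions,
$$\chi(W)=188-4e+\sum_p\Big(\frac4{|G_p|}-2\Big)=-1028+\sum_p(4n_p+2).\qquad∎$$

Each node contributes 6 to $\chi(W)$. This agrees with the local Euler characteristic computed by a different method in [BTV].

### 2.3. Two symmetric differentials strengthen the inequality

Inequality (1) gives $e\ge128/3$. We improve it as follows.

**Proposition 3.** *If $h^0(W)\ge2$, then $e\ge 224/5$.*

*Proof.* Two linearly independent sections of $W$ define a map
$$\omega:A=\mathcal O(2)^{\oplus2}\longrightarrow\operatorname{Sym}^2\Omega .$$

*Step 1: $\ker\omega$ is zero, or has rank one and degree at most 12.*

Suppose $\ker\omega\ne0$. Then the image of $\mathcal O^{\oplus2}\to W$ has rank one. Let $\delta$ be its degree. Its two independent sections define a pencil of curves of degree $\delta$, and these curves cover $S$.

An irreducible curve of degree at most 3 in $\mathbb P^3$ has geometric genus at most 1. A surface of general type is not covered by such curves, so $\delta\ge4$. The kernel of $\mathcal O^{\oplus2}\to W$ has degree $-\delta$. Twisting by $\mathcal O(2)$ gives $\deg\ker\omega=16-\delta\le12$.

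*Step 2: the Higgs bundle.*

Regard sections of $\operatorname{Sym}^2\Omega$ as symmetric bilinear forms on the tangent bundle. Define
$$E=A\oplus\Omega\oplus\mathcal O,\qquad \theta_v(a,\alpha,f)=\big(0,\ \omega(a)(v,\cdot),\ \alpha(v)\big).$$
Then
$$\theta_w\theta_v(a,\alpha,f)=\big(0,\ 0,\ \omega(a)(v,w)\big).\tag{3}$$
This is symmetric in $v$ and $w$, so $(E,\theta)$ is a Higgs bundle. It has rank 5, first Chern class $8H$, and slope $64/5$.

*Step 3: stability.*

Let $\mathcal F\subset E$ be a saturated $\theta$-invariant subsheaf of rank $r$, with $1\le r\le4$. We show that its slope is at most $12$, which is less than $64/5$.

Suppose first that $\mathcal F$ meets the summand $\mathcal O$ nontrivially. Since $\mathcal F$ is saturated, it contains $\mathcal O$. Then $\mathcal F/\mathcal O$ is a subsheaf of $A\oplus\Omega$, which is semistable of slope 16 by (I). So $\mathcal F$ has slope at most $16(r-1)/r\le12$.

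Suppose now that $\mathcal F\cap\mathcal O=0$, and let $(a,\alpha,f)$ lie in the generic fibre of $\mathcal F$. By (3), $\omega(a)=0$. Then $\theta_v(a,\alpha,f)=(0,0,\alpha(v))$ for every $v$, so $\alpha=0$. Thus $\mathcal F\subset\ker\omega\oplus\mathcal O$, and $\mathcal F$ projects injectively into $\ker\omega$. By Step 1, it has rank one and degree at most 12.

*Step 4: Chern numbers.*

We have
$$\operatorname{ch}_2(E)=2\cdot\frac{(2H)^2}{2}+\frac{128-2e}{2}=96-e,\qquad \frac{c_1(E)^2}{10}=\frac{256}{5}.$$
Lemma 1 gives $e\ge96-256/5=224/5$. ∎

### 2.4. Conclusion

Suppose $S$ has at least 173 singular points. Lemma 2 gives
$$h^0(W)\ge3\cdot173-514=5,$$
so $e\ge44.8$ by Proposition 3. On the other hand,
$$e\le304-\tfrac32\cdot173=44.5.$$
This contradiction proves Theorem A. ∎

## 3. Proof of Theorem B

### 3.1. The upper bound

We recall the known argument. Take a reduced curve of degree 12 with only ADE singularities, including $\kappa$ cusps. The double plane $S$ branched along it has singularities of the same types. Its canonical class is ample, $K_S^2=18$, and $c_2(\widetilde S)=114$. By (1), $114-8\kappa/3\ge6$, so $\kappa\le40$.

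The following observation is not needed in the proof. If $\kappa=40$, the lattice $A_2^{40}$ has a discriminant group of length 40, while its orthogonal complement in the unimodular lattice $H^2(\widetilde S,\mathbb Z)$ has rank only 32. As in [Ro], this forces 3-divisible sets of $A_2$ points, and hence triple covers. Our curve is the discriminant of a cubic. Creating cusps by extracting cube roots, as we do below, goes back to Hirano [Hi].

### 3.2. The singular points

Write the cubic of Theorem B as $\varphi(T)=a_3T^3+a_2T^2+a_1T+a_0$, where
$$a_3=z^3,\qquad a_2=y^3-x^3,\qquad a_1=3xy^2,\qquad a_0=3x^2y+z^3.$$
Its discriminant is the form of degree 12
$$F=a_1^2(a_2^2-4a_3a_1)+a_0(-4a_2^3+18a_3a_2a_1-27a_3^2a_0).\tag{4}$$
Put
$$P=a_2^2-3a_3a_1,\qquad Q=a_2a_1-9a_3a_0,\qquad R=a_1^2-3a_2a_0.$$
We use the classical identity
$$27a_3^2F=4P^3-(2a_2P-3a_3Q)^2,\tag{5}$$
and the following identity, which is checked by expanding:
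$$T\varphi(T)=(x+yT)^3+(z^3T-x^3)(T^3+1).\tag{6}$$

Every point of the curve $C=\{F=0\}$ falls into one of three cases.

**Case 1: $z\ne0$ and $\varphi$ has a triple root. This gives 27 cusps.**

These points form the scheme $Z$ defined in $\{z\ne0\}$ by $P=Q=0$, where
$$P=(y^3-x^3)^2-9xy^2z^3,\qquad Q=3xy^2(y^3-x^3)-9z^3(3x^2y+z^3).$$
If $xy=0$, then $P=0$ forces $x=y=0$, and then $Q\ne0$. So $xy\ne0$ on $Z$, and $P=0$ then forces $x^3\ne y^3$.

Set $y=1$ and $v=x^3$. The equation $P=0$ reads $z^3=(1-v)^2/(9x)$. Substituting this into $Q$ gives
$$\frac{1-v}{9x^2}\,\big(v^3+24v^2+3v-1\big).$$
The cubic in $v$ has discriminant $3^{10}\neq 0$, and neither 0 nor 1 is a root. Each of its three roots gives three values of $x$, and each of those gives three values of $z$.

So $Z$ consists of 27 reduced points. At each of them, $P$ and $2a_2P-3a_3Q$ are local coordinates. By (5), each is an ordinary cusp of $C$.

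**Case 2: $z\ne0$ and $\varphi$ has a root $s$ of multiplicity exactly two. This gives 9 cusps.**

Keep the number $s$ fixed and write $\varphi(s+T)=\sum b_iT^i$. The discriminant is invariant under translation, so (4) also holds with $b_i$ in place of $a_i$. At our point, $b_0=b_1=0$ and $b_2\ne0$. Hence, near this point,
$$F=u_1b_1^2+u_0b_0\tag{7}$$
with units $u_0,u_1$. The point is singular exactly when $db_0=0$ there. Since $\partial b_0/\partial z=3z^2(s^3+1)$, this requires $s^3=-1$.

Let $s^3=-1$. Evaluating (6) and its $T$-derivative at $T=s$ gives
$$s\,b_0=(x+sy)^3,\qquad b_0+s\,b_1=3y(x+sy)^2+3s^2(sz^3-x^3).$$
So $b_0=b_1=0$ exactly at the points
$$(-s:1:z)\quad\text{with } z^3=1/s.$$
The three values of $s$ give nine points. They satisfy $x^3=y^3$, so they do not belong to Case 1.

At each of them $\partial b_1/\partial z=9s^2z^2\ne0$. Thus $\xi=x+sy$ and $\eta=b_1$ are local coordinates in the chart $y=1$. Equation (7) becomes $F=u_1\eta^2+(u_0/s)\,\xi^3$, which is an ordinary cusp.

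**Case 3: $z=0$. This gives 4 cusps.**

Expanding (4) gives $F\equiv F_0+z^3F_1\pmod{z^6}$, where
$$F_0=3x^2y\,(4x^3-y^3)(y^3-x^3)^2,\qquad F_1=4x^9-174x^6y^3+66x^3y^6-4y^9.$$
At a root of $F_0$, the pair $(x^3,y^3)$ is proportional to $(0,1)$, $(1,0)$, $(1,4)$ or $(1,1)$. At these pairs $F_1$ takes the values $-4$, $4$, $108$ and $-108$.

So near each such point, $F=F_0+(\text{unit})\cdot z^3$. The four simple roots of $F_0$ are smooth points of $C$. The four double roots, given by $x=0$ and $x^3=y^3$, are ordinary cusps.

The singularities of $C$ are therefore exactly $27+9+4=40$ ordinary cusps. Since they are finite in number, $C$ is reduced. Since they are unibranch, $C$ is irreducible. With §3.1, this proves $k(12)=40$.

### 3.3. The Alexander polynomial and the rank

Let $q$ be the dimension of the cokernel of the map $\mathbb C[x,y,z]_7\to\mathbb C^{40}$ given by evaluation at the cusps. For an irreducible curve of degree 12 with only nodes and ordinary cusps, the Alexander polynomial is $(t^2-t+1)^q$, by results of Zariski and Libgober. The Mordell–Weil rank of $Y^2=X^3+F$ is $2q$. For both statements see [CL] and [Kl, §1 and Proposition 3.1].

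The space of septics has dimension 36. To obtain $q=5$, we must show that exactly one septic, up to scale, passes through the cusps.

Up to sign, $P,Q,R$ are the maximal minors of
$$\begin{pmatrix}3a_3&a_2&a_1\\ a_2&a_1&3a_0\end{pmatrix}.$$
They have no common zero on $z=0$, and $3a_3R=a_2Q-a_1P$. So they define the reduced scheme $Z$. By the Hilbert–Burch theorem they generate its homogeneous ideal. A septic through $Z$ therefore has the form $\alpha P+\beta Q+\gamma R$ with linear forms $\alpha,\beta,\gamma$. We write $\alpha=\alpha_xx+\alpha_yy+\alpha_zz$, and similarly for $\beta$ and $\gamma$.

Substitution gives the following values at the other 13 cusps.

| Cusps | $(P:Q:R)$ |
|---|---|
| $z=0,\ x^3=y^3$ | $(0:0:1)$ |
| $(0:1:0)$ | $(1:0:0)$ |
| $(-s:1:z)$ with $s^3=-1,\ z^3=1/s$ | $(1:-2s:s^2)$ |

The first row imposes $\gamma=\gamma_zz$, and the second imposes $\alpha_y=0$. The third says that, for each of the three values of $s$, the form $\alpha-2s\beta+s^2\gamma$ vanishes on the line $x+sy=0$.

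Evaluating this form at $(0:0:1)$ for the three values of $s$ gives $\alpha_z=\beta_z=\gamma_z=0$. Evaluating it at $(-s:1:0)$ gives $\beta_x=0$ and $\alpha_x=-2\beta_y$.

So the septics through all 40 cusps are the multiples of $yQ-2xP$. This form is nonzero, because it contains the term $-9yz^6$. Hence $q=40-35=5$, which completes the proof of Theorem B. ∎
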